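\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Focusing mirrors in hyperbolic billiards]
{Focusing mirrors of arbitrary shape\\ in higher dimensional\\ hyperbolic billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension $d\geq3$ a sufficiently small piece of any $C^4$ hypersurface with positive definite second fundamental form is a focusing wall of a billiard with non-zero Lyapunov exponents. The other walls can be chosen flat. This extends Donnay's planar theorem to all dimensions and removes the assumption of sphericity from the construction of Bunimovich and Reh\'a\v{c}ek. The other walls can also be chosen dispersing, in such a way that hyperbolicity survives all $C^4$-small perturbations of all the walls. We also give a criterion for mirrors which are not small. The proofs rest on Bialy's observation that, near the boundary, the second variation of length has opposite signs in the longitudinal and the transversal directions.
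\end{abstract}

\maketitle

\section{Introduction and Background}

This paper deals with the question whether the planar theory of chaotic billiards with general focusing walls has a counterpart in dimension $d\geq3$. The question goes back at least to Wojtkowski's paper \cite{W3}; see also \cite{A}. The obstacle is astigmatism: a mirror focuses an oblique beam strongly in the plane of reflection, but arbitrarily weakly across this plane. Our main result is that astigmatism puts no restriction on the local shape of a strictly convex mirror. Moreover, billiards with such a mirror can be hyperbolic in a way that is stable under perturbations.

We consider bounded tables in $\R^d$, $d\geq3$, with piecewise smooth boundary. Let $N$ be the unit normal pointing out of the table, $S=dN$ the shape operator, and $B(\xi,\zeta)=\ip{S\xi}{\zeta}$. A wall is \emph{focusing} if $B$ is positive definite and \emph{dispersing} if $B$ is negative definite. The billiard is \emph{hyperbolic} if all $2d-2$ Lyapunov exponents of the billiard map are non-zero almost everywhere with respect to the Liouville measure. We write $x=(y,z)\in\R^{d-1}\times\R$, and $e_z$ is the vertical unit vector.

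\begin{definition}\label{def}
\begin{enumerate}[(a)]
\item Let $f$ be a $C^4$ function with positive definite Hessian on a compact convex domain $D\subset\R^{d-1}$, positive on $\partial D$ and negative somewhere. The part $\Gamma_f$ of its graph where $f\leq0$ is called a \emph{cap}. Its normal $N$ points downwards.
\item A \emph{series} of reflections consists of points $x_1,\dots,x_m\in\Gamma_f$ and unit vectors $v_0,\dots,v_m$ such that
$$x_{i+1}-x_i=l_iv_i,\qquad v_{i-1}-v_i=2s_iN(x_i),\qquad l_i,s_i>0.$$
\item A \emph{Jacobi field} along a series is the derivative $\xi_i=\delta x_i$, $w_i=\delta v_i$ of a one-parameter family of series.
\item A cap is \emph{absolutely focusing} if
\begin{enumerate}[(i)]
\item no series has a non-zero Jacobi field with $w_0=w_m=0$;
\item no geodesic arc of positive length in the cap has a non-zero normal Jacobi field whose covariant derivative vanishes at both ends.
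\end{enumerate}
\end{enumerate}
\end{definition}

In optical terms, (i) says that two infinitesimally close parallel rays are never parallel again after a series of reflections. Condition (ii) says the same about rays gliding along the mirror. The definition is modelled on the planar notion of Donnay \cite{D} and Bunimovich \cite{Bu2}; in the plane (ii) is void.

The first hyperbolic billiards with focusing walls were found by Bunimovich \cite{Bu1}, who used circular arcs. Wojtkowski \cite{W2} and Markarian \cite{M} found open classes of admissible arcs. Donnay \cite{D} proved that every sufficiently short piece of a smooth curve of positive curvature is admissible, and remains so when perturbed.

For $d\geq3$ much less is known. Hemispherical mirrors can produce linearly stable orbits even when they are far apart; see \cite{W3} and the correction in \cite{A}. Bunimovich and Reh\'a\v{c}ek \cite{BR1,BR2} obtained hyperbolic billiards by attaching suitably small spherical caps to a box, and they treated ergodicity in \cite{BR3}. Wojtkowski \cite{W4} simplified and extended the construction by exploiting spherical symmetry. Other examples are built from cylinders \cite{P,BD,W4,GS}. To our knowledge, no hyperbolic billiard with a non-spherical focusing wall was known for $d\geq3$. In particular, no example with a focusing wall was known to be stable under perturbations of the boundary. We prove the following.

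\begin{theorem}\label{small}
Let $p$ be a point of a $C^4$ hypersurface $\Sigma\subset\R^d$ at which the second fundamental form is positive definite. Then the cap cut off from $\Sigma$ near $p$ by a hyperplane parallel and sufficiently close to $T_p\Sigma$ is absolutely focusing.
\end{theorem}

For an open rectangular box $P\subset\R^{d-1}$ containing $\{f\leq0\}$, put
$$\Omega(f,P,H)=\big(P\times(0,H)\big)\cup\{f(y)<z\leq0\}.$$
All the walls of this table except $\Gamma_f$ are flat.

\begin{theorem}\label{box}
Let $\Gamma_f$ be absolutely focusing. There exist $H_0$ and a neighborhood of $f$ in $C^4(D)$ such that the billiard in $\Omega(\tilde f,P,H)$ is hyperbolic for all $\tilde f$ in this neighborhood, all boxes $P\supset\{\tilde f\leq0\}$ and all $H\geq H_0$.
\end{theorem}

Here the mirror may be perturbed, but the box has to remain a box. In the next theorem every wall may be perturbed.

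\begin{theorem}\label{stable}
Let $\Sigma$ and $p$ be as in Theorem \ref{small}. There is a bounded table whose walls lie on finitely many $C^4$ hypersurfaces and meet pairwise transversally, with the following properties. One wall is a neighborhood of $p$ in $\Sigma$ and is focusing, and the others are dispersing. The billiard is hyperbolic, and it remains hyperbolic after any sufficiently $C^4$-small perturbation of all these hypersurfaces.
\end{theorem}

The main difficulty is to control arbitrarily long series of almost tangent reflections without the help of symmetry. The idea comes from Bialy \cite{Bi}. He showed that at an almost tangent reflection the second variation of length is negative on longitudinal vectors and positive on transversal ones, and he deduced the existence of conjugate points. We extend this splitting to whole series, uniformly in the number of reflections, and use it to obtain a priori estimates. Indeed, if a symmetric bilinear form $\Phi$ is negative on $\lambda$ and positive on $\eta$, then
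$$\Phi(\eta+\lambda,\eta-\lambda)=\Phi(\eta,\eta)-\Phi(\lambda,\lambda)$$
controls both components, whatever the coupling between them.

We do not prove ergodicity, and our tables are not convex. We also do not know whether Theorem \ref{stable} can hold without dispersing walls.

Sections 2 and 3 contain the second variation formulas. In Section 4 we prove Theorem \ref{small} and give examples. One of them shows that half of a closed convex hypersurface always violates (i). Theorems \ref{box} and \ref{stable} are proved in Sections 5 and 6.

\section{The second variation along one chord}

Fix a cap $\Gamma_f$. Positive constants $c,C$, and those implicit in $O(\cdot)$, may change from line to line. They are the same for all caps in a $C^4$ neighborhood of $\Gamma_f$, and they never depend on the number of reflections.

Consider a chord from $x$ to $x'=x+lv$, $|v|=1$. Primes refer to $x'$, and $\Delta$ denotes the increment from $x$ to $x'$. Let $\pi$ be the orthogonal projection to $v^\perp$, and put
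$$s=-\ip vN,\quad s'=\ip v{N'},\quad u=v+sN,\quad u'=v-s'N',$$
$$n=\pi N=N+sv,\qquad n'=\pi N'=N'-s'v .$$
Thus $u,u'$ are the tangential components of $v$, and $\pi u=sn$, $\pi u'=-s'n'$. Taylor's formula for $f$ gives $cl\leq s,s'\leq Cl$. The increments of $N$, $n$, $u$ and $Su$ are $O(l)$.

Let $F$ be the signed distance to the graph of $f$, with $\nabla F=N$ on the graph. Near the cap $F$ is $C^4$, and it depends continuously on $f$ in the $C^4$ topology. On the cap, $\nabla^2F$ equals $S$ on tangent vectors and annihilates $N$. For a short chord write
$$g(\tau):=F(x+\tau v)=\tau(\tau-l)k(\tau),\qquad \mu=k_\tau/k ,\qquad 0\leq\tau\leq l.$$
The function $k$ is a second divided difference of $g$. Hence it is the integral of $g_{\tau\tau}(\alpha l+\beta\tau)$ over the triangle $\alpha,\beta\geq0$, $\alpha+\beta\leq1$, and
\begin{equation}\label{k}
k=\tfrac12B(u,u)+O(l),\quad k_\tau=\tfrac16F_3+O(l),\quad k_{\tau\tau}=\tfrac1{12}F_4+o(1).
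\end{equation}
Here $F_j=\nabla^jF(x)(v,\dots,v)$, and the last error is bounded by the oscillation of $\nabla^4F$ on the chord. So for short chords $k\geq c$, and $\mu,\mu_\tau$ are bounded. Differentiating $g$ at $0$ and at $l$ we obtain
\begin{equation}\label{ends}
\begin{gathered}
s=lk(0),\qquad s'=lk(l),\\
\frac{B(u,u)}{s}=\frac2l-2\mu(0),\qquad \frac{B(u',u')}{s'}=\frac2l+2\mu(l).
\end{gathered}
\end{equation}
In particular,
\begin{equation}\label{ratio}
|\log(s'/s)|\leq Cl .
\end{equation}
This holds for all chords, because $s'/s$ is always bounded above and below.

When $u\neq0$, a tangent vector at $x$ splits uniquely into a \emph{longitudinal} and a \emph{transversal} part:
$$\xi=\lambda+\eta,\qquad \lambda=\lambda_a=\frac as\,u,\qquad B(u,\eta)=0 .$$
The same applies at $x'$, and $\pi\lambda=an$, $\pi\lambda'=-a'n'$. The transversal part is $B$-orthogonal to $u$, whereas in \cite{Bi} it is orthogonal to $u$. For pairs of tangent vectors at the ends of the chord define
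$$q(\xi,\zeta)=\frac1l\ip{\pi\Delta\xi}{\pi\Delta\zeta}-sB(\xi,\zeta)-s'B(\xi',\zeta').$$
Put $\bar a=|a|+|a'|$ and $\bar\eta=|\eta|+|\eta'|$.

\begin{proposition}\label{chord}
For all sufficiently short chords
\begin{equation}\label{exact}
\begin{split}
q(\lambda_a,\lambda_b)={}&-\frac1l\ip{\Delta(an)}{\Delta(bn)}\\
&+2\Big(\mu(0)-\frac{s^2}l\Big)ab-2\Big(\mu(l)+\frac{s'^2}l\Big)a'b',
\end{split}
\end{equation}
and the following estimates hold:
\begin{enumerate}[(a)]
\item $q(\lambda_a,\lambda_a)\leq-c(\Delta a)^2/l+Cl\bar a^2$,
\item $q(\eta,\eta)\geq c|\Delta\eta|^2/l-Cl\bar\eta^2$,
\item $|q(\lambda_a,\eta)|\leq C(|\Delta a|+l\bar a)(|\Delta\eta|+l\bar\eta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\pi\Delta\lambda_a=-(an+a'n')$ and
$$\ip{an+a'n'}{bn+b'n'}=2ab|n|^2+2a'b'|n'|^2-\ip{\Delta(an)}{\Delta(bn)}.$$
Since $|n|^2=1-s^2$ and $|n'|^2=1-s'^2$, formula \eqref{exact} follows from \eqref{ends}. Next,
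$$|\Delta(an)|^2\geq c(\Delta a)^2-Cl^2\bar a^2,\qquad |\mu(0)a^2-\mu(l)a'^2|\leq C\bar a|\Delta a|+Cl\bar a^2 .$$
Young's inequality now gives (a).

For (b), note that $\ip{Su}{\Delta\eta}=\ip{Su-S'u'}{\eta'}=O(l\bar\eta)$, while $\ip{Su}v=B(u,u)\geq c$. Writing $\Delta\eta=\pi\Delta\eta+\ip v{\Delta\eta}v$, we get $|\Delta\eta|\leq C(|\pi\Delta\eta|+l\bar\eta)$. This implies (b).

In (c) the terms with $B$ vanish, so
$$-l\,q(\lambda_a,\eta)=a\ip N{\eta'}-a'\ip{N'}\eta+(as-a's')\ip v{\Delta\eta}.$$
By \eqref{ends}, $|as-a's'|\leq Cl(|\Delta a|+l\bar a)$. Expand $N'=\nabla F(x+lv)$ at $x$, and $N=\nabla F(x'-lv)$ at $x'$. In the products with $\eta$ and $\eta'$ respectively, the terms of order zero and one vanish, because these vectors are tangent and transversal. Therefore
$$a\ip N{\eta'}-a'\ip{N'}\eta=\frac{l^2}2\nabla^3F(x)(v,v,a\eta'-a'\eta)+O(l^3\bar a\bar\eta).$$
Since $a\eta'-a'\eta=a\Delta\eta-(\Delta a)\eta$, we obtain (c).
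\end{proof}

\section{Second variation formulas for a series}

For a series put $\theta=2\sum s_i$. Since $\ip N{e_z}\leq-c$ on the cap,
\begin{equation}\label{theta}
c\theta\leq\ip{v_m-v_0}{e_z}\leq\theta,\qquad\text{hence}\qquad \sum l_i\leq C\theta\leq C .
\end{equation}
By \eqref{ratio} all the $s_i$ are comparable, that is,
\begin{equation}\label{comparable}
c\theta/m\leq s_i\leq C\theta/m .
\end{equation}
In particular $m\leq C/s_1$, so no orbit makes infinitely many consecutive reflections in a cap.

Let $\pi_i$ be the projection to $v_i^\perp$. Jacobi fields are exactly the solutions of
\begin{equation}\label{jacobi}
w_i\perp v_i,\qquad \pi_i(\xi_{i+1}-\xi_i)=l_iw_i,\qquad w_{i-1}-w_i-2s_iS\xi_i\in\R N_i .
\end{equation}
We use the notation
$$J_-=\pi_0\xi_1,\qquad J_+=\pi_m\xi_m,\qquad W=|w_0|+|w_m| .$$
A Jacobi field is determined by $(J_-,w_0)$.

The series is a critical point of the optical length between two plane fronts,
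$$\Psi(x_1,\dots,x_m)=\ip{v_0}{x_1}+\sum_{i=1}^{m-1}|x_{i+1}-x_i|-\ip{v_m}{x_m}.$$
Its second variation is
\begin{align*}
\Phi(\xi,\zeta)&=\sum_{i=1}^{m-1}\frac1{l_i}\ip{\pi_i\Delta\xi_i}{\pi_i\Delta\zeta_i}-2\sum_{i=1}^ms_iB(\xi_i,\zeta_i)\\
&=\sum_{i=1}^{m-1}q_i(\xi,\zeta)-s_1B(\xi_1,\zeta_1)-s_mB(\xi_m,\zeta_m),
\end{align*}
where $\Delta\xi_i=\xi_{i+1}-\xi_i$ and $q_i$ is the form of the $i$-th chord. If $\xi$ is a Jacobi field and $\zeta$ is arbitrary, then \eqref{jacobi} and summation by parts give
\begin{equation}\label{green}
\Phi(\xi,\zeta)=\ip{w_m}{\zeta_m}-\ip{w_0}{\zeta_1},\qquad \Phi(\xi,\xi)=\ip{w_m}{J_+}-\ip{w_0}{J_-}.
\end{equation}

Call a series \emph{glancing} if all $s_i\leq s_*$, where $s_*\leq1/2$ is so small that Proposition \ref{chord} applies to its chords. The incoming and the outgoing ray at $x_i$ have the same $s_i$ and the same tangential component $u_i$. So the splitting $\xi=\lambda+\eta$, $\lambda_i=a_iu_i/s_i$, is defined along a glancing series. Put
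$$\|\xi\|=\max_i(|a_i|+|\eta_i|),\qquad E(\xi)=\frac{a_1^2}{s_1}+\frac{a_m^2}{s_m}+\sum_{i=1}^{m-1}\frac{(\Delta a_i)^2+|\Delta\eta_i|^2}{l_i}.$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{sobolev}
|a_i|+|\eta_i-\eta_1|\leq C\sqrt{\theta E(\xi)} .
\end{equation}
Summing Proposition \ref{chord} over the chords, we get for any longitudinal field $\lambda$ and any transversal field $\eta$:
\begin{gather}
\Phi(\lambda,\lambda)\leq-cE(\lambda)+C\theta\|\lambda\|^2,\qquad \Phi(\eta,\eta)\geq cE(\eta)-C\theta\|\eta\|^2,\label{signs}\\
|\Phi(\lambda,\eta)|\leq C\max s_i\,\big(E(\lambda)+\theta\|\lambda\|^2\big)^{1/2}\big(E(\eta)+\theta\|\eta\|^2\big)^{1/2}.\label{mixed}
\end{gather}

Now let $\xi=\lambda+\eta$ be a Jacobi field. For any field $\zeta$ we have $|\pi_0\zeta_1|,|\pi_m\zeta_m|\leq\|\zeta\|$. Hence
\begin{equation}\label{boundary}
|J_\pm|\leq\|\xi\|,\qquad|\Phi(\xi,\zeta)|\leq W\|\zeta\| .
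\end{equation}
Take $\zeta=\eta-\lambda$. The mixed terms cancel, and the opposite signs in \eqref{signs} give the basic estimate
\begin{equation}\label{energy}
E(\xi)\leq C\big(W\|\xi\|+\theta\|\xi\|^2\big).
\end{equation}

\begin{theorem}\label{short}
There is $\theta_0>0$ such that every Jacobi field along a series with $\theta\leq\theta_0$ satisfies
\begin{gather}
|J_-|+|J_+|\leq CW/\theta,\label{focal}\\
\Phi(\xi,\xi)\geq-C\theta\big(W^2+\min(|J_-|,|J_+|)^2\big).\label{weak}
\end{gather}
If $m=1$, then \eqref{focal} holds with no restriction on $\theta$.
\end{theorem}

Roughly speaking, the series acts as a lens of strength $\theta$. The lower bound \eqref{focal} on this strength will give Theorem \ref{box}. The upper bound \eqref{weak} is needed for Theorem \ref{stable}.

\begin{proof}
For $m=1$, \eqref{jacobi} gives $\theta|S\xi_1|\leq W$, which proves the last claim. Now let $\theta$ be small, so that the series is glancing, and write $E=E(\xi)$.

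We first prove \eqref{weak}. Since $\ip{Su_1}{\eta_1}=0$ and $\ip{Su_1}{v_0}\geq c$, we have $|\eta_1|\leq C|\pi_0\eta_1|\leq C(|J_-|+|a_1|)$. By \eqref{sobolev}, $\|\xi\|\leq C(|J_-|+\sqrt{\theta E})$. Hence, by \eqref{signs} and \eqref{boundary},
\begin{align*}
\Phi(\xi,\xi)&=\Phi(\eta,\eta)-\Phi(\lambda,\lambda)+2\Phi(\xi,\lambda)\\
&\geq cE-C\theta|J_-|^2-C\theta^2E-CW\sqrt{\theta E}\\
&\geq-C\theta(|J_-|^2+W^2).
\end{align*}
Reversing the series gives the same inequality with $J_+$.

To prove \eqref{focal} we extend $e=\eta_1$ to an almost constant transversal field:
\begin{equation}\label{test}
\zeta_i=e-\alpha_iN_i-\beta_iu_i,\qquad \alpha_i=\ip e{N_i},\quad\beta_i=\frac{\ip e{Su_i}}{B(u_i,u_i)} .
\end{equation}
Here $\alpha_1=\beta_1=0$ and $\Delta\beta_i=O(l_i|e|)$, so $\beta_i=O(\theta|e|)$. It follows that
$$\Delta\alpha_i=l_i\ip e{Su_i}+O(l_i^2|e|)=O(\theta l_i|e|),$$
and $\alpha_i=O(\theta^2|e|)$. Using also $\pi_iu_{i+1}=O(l_i)$, we find
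$$|\zeta_i-e|\leq C\theta|e|,\qquad|\Delta\zeta_i|\leq Cl_i|e|,\qquad|\pi_i\Delta\zeta_i|\leq C\theta l_i|e| .$$
By \eqref{mixed} and \eqref{sobolev}, $|\Phi(\lambda,\zeta)|\leq C\theta|e|\sqrt{\theta E}$. The first sum in the definition of $\Phi(\eta,\zeta)$ has the same bound, because $\sum|\Delta\eta_i|\leq C\sqrt{\theta E}$. In the second sum, $B(\eta_i,\zeta_i)\geq c|e|^2-C|e|\sqrt{\theta E}$ for small $\theta$. Thus
$$-CW|e|\leq\Phi(\xi,\zeta)\leq-c\theta|e|^2+C\theta|e|\sqrt{\theta E},$$
and so $|e|\leq CW/\theta+C\sqrt{\theta E}$. Now \eqref{sobolev} and \eqref{energy} give
$$\|\xi\|\leq CW/\theta+C\sqrt{\theta W\|\xi\|}+C\theta\|\xi\|\leq CW/\theta+C\theta\|\xi\| .$$
For small $\theta$ this yields $\|\xi\|\leq CW/\theta$, and \eqref{focal} follows.
\end{proof}

\section{Proof of Theorem \ref{small}, Examples}

Take $p$ as the origin and $T_p\Sigma$ as the horizontal plane. Fix one cap around $p$ and use the constants associated with it. Consider a series lying in the $\varepsilon$-ball around $p$, where $N=-e_z+O(\varepsilon)$. Then $s_1=|\ip{v_0}{e_z}|+O(\varepsilon)$ and $s_m=|\ip{v_m}{e_z}|+O(\varepsilon)$. If $m=1$, then $\theta=2s_1$. If $m\geq2$, then $s_1,s_m=O(\varepsilon)$, since the chords are short. Using \eqref{theta}, we conclude that
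\begin{equation}\label{tiny}
\begin{gathered}
\theta=2|\ip{v_0}{e_z}|+O(\varepsilon)=2|\ip{v_m}{e_z}|+O(\varepsilon)\quad\text{for all }m,\\
\theta=O(\varepsilon)\quad\text{for }m\geq2 .
\end{gathered}
\end{equation}
So for small $\varepsilon$ Theorem \ref{short} gives \eqref{focal} for every series in this ball. This implies (i).

A unit speed geodesic $\gamma$ in the ball satisfies $\ip{\ddot\gamma}{e_z}\geq c$ and $\ip{\dot\gamma}{e_z}=O(\varepsilon)$. Hence its length $T$ is $O(\varepsilon)$. In a parallel normal frame the Jacobi equation is $\ddot j=-R(t)j$, where $c\leq R(t)\leq C$ by the Gauss equation. If $\dot j(0)=0$ and $|j(0)|=1$, then $j(t)=j(0)+O(T^2)$. Thus $\ip{\dot j(T)}{j(0)}\leq-cT+CT^3<0$. This proves (ii) and the theorem. \qed

\begin{example}\label{sphere}
A cap of the unit sphere of angular radius $\omega$ is absolutely focusing if and only if $\omega<\pi/4$. So Theorem \ref{box} applies to all these caps and to all their $C^4$-small perturbations.

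\begin{proof}
Condition (ii) holds, since the geodesic arcs in the cap are shorter than $\pi$. A series with $m\geq2$ advances along a great circle by equal steps $2\varphi$, with $s_i=s=\sin\varphi$ and $l_i=2s$. It stays in the cap, so $2(m-1)\varphi\leq2\omega$. Transversal vectors are orthogonal to the plane of the circle, and $n=n'$ for every chord. Hence $\Phi(\lambda,\eta)=0$ and $\Phi(\lambda,\lambda)=-(1-s^2)E(\lambda)$.

If $W=0$, then \eqref{green} forces $\lambda=0$, and \eqref{jacobi} becomes
$$\eta_{i+1}+\eta_{i-1}=2\cos(2\varphi)\,\eta_i,\qquad\eta_0=\eta_1,\quad\eta_{m+1}=\eta_m .$$
Thus $\eta_i=\cos((2i-1)\varphi)\,e$, and a non-zero solution exists exactly when $\sin2m\varphi=0$. For $\omega<\pi/4$ this is impossible, since $0<2m\varphi\leq4(m-1)\varphi<\pi$. For $\omega\geq\pi/4$ take $m=2$ and $\varphi=\pi/4$.
\end{proof}
\end{example}

In the plane there are no transversal vectors, and the open semicircle satisfies (i). In higher dimensions no choice of shape allows so large a mirror. The argument is the one used in \cite{Bi} to produce conjugate points.

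\begin{example}
Let $\Sigma\subset\R^d$, $d\geq3$, be a closed hypersurface with positive definite $B$, and let $e$ be a unit vector. Then (i) fails for a series with $m=2$ in the open half $\Sigma_e=\{\ip Ne>0\}$.

\begin{proof}
Each pair of distinct points of $\Sigma_e$ determines a series, and these pairs form a connected set. A vector in the kernel of $\Phi$ is a Jacobi field with $w_0=w_2=0$. So it suffices to show that the largest eigenvalue of $\Phi$ is positive for one pair and non-positive for another. For close points $\Phi$ is positive on the fields with $\xi_1=0$ and $0\neq\xi_2\perp u_2$.

For the other pair, maximize $\ip e{x_1}+|x_2-x_1|+\ip e{x_2}$ over pairs of points of the convex body bounded by $\Sigma$. The maximum exceeds $2\max_\Sigma\ip ex$. Hence at a maximum point $x_1\neq x_2$ and $v_1\neq\pm e$. The partial gradients $e-v_1$ and $e+v_1$ are then non-zero. So $x_1,x_2\in\Sigma$, and these gradients are outer normals. Both have positive product with $e$. We have obtained a series in $\Sigma_e$ with $v_0=e$, $v_2=-e$ which maximizes $\Psi$, so that $\Phi\leq0$.
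\end{proof}
\end{example}

\section{Long series, Proof of Theorem \ref{box}}

We first remove the restriction on $\theta$ in \eqref{focal}.

\begin{proposition}\label{long}
If $\Gamma_f$ is absolutely focusing, then \eqref{focal} holds, with one constant $C$, for all series in all caps sufficiently $C^4$-close to $\Gamma_f$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of caps converging to $\Gamma_f$ in $C^4$, with series and non-zero Jacobi fields such that $W=o(\theta(|J_-|+|J_+|))$. We omit the index of the sequence and pass to subsequences freely. By Theorem \ref{short} and \eqref{theta}, $\theta_0\leq\theta\leq C$. By \eqref{comparable}, all $s_i$ and $l_i$ are comparable to $1/m$.

Suppose that $m$ stays bounded. Normalize by $\max|\xi_i|=1$, so that $W\to0$. Passing to the limit in \eqref{jacobi} we get a series in $\Gamma_f$ violating (i).

So $m\to\infty$, and the series are glancing. Normalize by $\|\xi\|=1$. Then $W\to0$, and $E(\xi)\leq C$ by \eqref{energy}. The lengths of the polygons $x_1\dots x_m$ tend to some $T\in(0,\infty)$. Parametrize the polygons on $[0,T]$ proportionally to length, with vertices at times $t_i$. By \eqref{k} and \eqref{ends},
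$$2s_i=l_iB(u_i,u_i)+O(l_i^2),\qquad \Delta u_i=-l_iB(u_i,u_i)N_i+O(l_i^2).$$
By the Arzel\`a--Ascoli theorem the polygons converge uniformly, together with their directions, to a unit speed curve $\gamma$ in $\Gamma_f$. It satisfies $\ddot\gamma=-\kappa N$ with $\kappa=B(\dot\gamma,\dot\gamma)$, so it is a geodesic.

The piecewise linear interpolations of $a_i$ and $\eta_i$ are bounded in the Sobolev space $H^1(0,T)$. They converge, weakly in $H^1$ and uniformly, to a function $a$ and a field $\eta$ tangent to $\Gamma_f$ along $\gamma$. We have
\begin{equation}\label{limit}
a(0)=a(T)=0,\qquad B(\dot\gamma,\eta)=0,\qquad\max(|a|+|\eta|)=1 .
\end{equation}
The first relation holds because $a_1^2\leq s_1E(\xi)$ and $a_m^2\leq s_mE(\xi)$.

For test fields $\zeta$ with bounded $\|\zeta\|$ and $E(\zeta)$, we have $\Phi(\xi,\zeta)\to0$ by \eqref{boundary}. The mixed terms tend to zero by \eqref{mixed}. So we may test the two components separately. We shall show that both vanish, contradicting \eqref{limit}.

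\emph{The longitudinal component.} Let $b\in C_c^\infty(0,T)$ and $b_i=b(t_i)$. Then $\sum q_i(\lambda_a,\lambda_b)\to0$. We compute the limit of this sum from \eqref{exact}. Let $F_3,F_4$ now denote the derivatives of $F$ at $\gamma$ in the direction $\dot\gamma$, and put $\nu=F_3/(3\kappa)$. Uniformly over the chords we have, by \eqref{k} and \eqref{ends},
$$\mu\to\nu,\qquad\frac{\mu(l)-\mu(0)}l\to\frac{F_4}{6\kappa}-\nu^2,\qquad\frac sl,\ \frac{s'}l\to\frac\kappa2 .$$
Moreover $\Delta(an)=(\Delta a)n'+a\Delta n$, where $\Delta n=l\pi Su+O(l^2)$. Hence
$$|n'|\to1,\qquad\frac{|\Delta n|^2}{l^2}\to|S\dot\gamma|^2-\kappa^2,$$
and $2\ip{n'}{\Delta n}=s^2-s'^2+|\Delta n|^2=O(l^2)$. The difference quotients of $a$ converge weakly in $L^2$ and enter linearly, while all the other factors converge uniformly. We obtain
\begin{equation}\label{longitudinal}
\int_0^T\Big[\dot a\dot b+2\nu\frac{d}{dt}(ab)+\Big(|S\dot\gamma|^2+\frac{F_4}{3\kappa}-2\nu^2\Big)ab\Big]dt=0 .
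\end{equation}

Differentiating $|\nabla F|^2=1$ twice gives $\nabla^3F(\dot\gamma,\dot\gamma,N)=-|S\dot\gamma|^2$. Since $\ddot\gamma=-\kappa N$, it follows that
$$\dot\kappa=F_3,\qquad\dot F_3=F_4+3\kappa|S\dot\gamma|^2,\qquad\dot\nu=\frac{F_4}{3\kappa}+|S\dot\gamma|^2-3\nu^2 .$$
So the coefficient of $ab$ in \eqref{longitudinal} is $\dot\nu+\nu^2$. After an integration by parts \eqref{longitudinal} reads
$$\int_0^T(\dot a+\nu a)(\dot b+\nu b)\,dt=0 .$$
Since $a\in H^1_0(0,T)$, by density we may take $b=a$. Then $\dot a+\nu a=0$ and $a(0)=0$, so $a=0$.

\emph{The transversal component.} For a field $h$ along $\gamma$, tangent to $\Gamma_f$ and orthogonal to $\dot\gamma$, put $\hat h=h-\kappa^{-1}B(\dot\gamma,h)\dot\gamma$. By \eqref{limit}, $\eta=\hat\jmath$ for such a field $j$ of class $H^1$.

Given $h$ of class $C^1$, define $\zeta_i$ by formula \eqref{test} with $h(t_i)$ in place of $e$. The quotients $\Delta x_i/l_i$ and $\Delta u_i/l_i$ converge uniformly to $\dot\gamma$ and $\ddot\gamma$. Therefore $\zeta_i$ and $\Delta\zeta_i/l_i$ converge uniformly to $\hat h$ and $d\hat h/dt$. The relation $\Phi(\eta,\zeta)\to0$ gives
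$$\int_0^T\Big[\Big\langle\pi\frac{d\hat\jmath}{dt},\pi\frac{d\hat h}{dt}\Big\rangle-\kappa B(\hat\jmath,\hat h)\Big]dt=0,$$
where $\pi$ is the projection to $\dot\gamma^\perp$.

The vector $d\hat h/dt$ is tangent to $\Gamma_f$, because $B(\dot\gamma,\hat h)=0$. As $\gamma$ is a geodesic, $\pi\,d\hat h/dt$ is the covariant derivative $\nabla_th$. The same holds for $j$. By the Gauss equation,
$$\kappa B(\hat\jmath,\hat h)=\kappa B(j,h)-B(\dot\gamma,j)B(\dot\gamma,h)=\ip{R(j,\dot\gamma)\dot\gamma}h .$$
So the integral is the index form of $\gamma$ evaluated on $j$ and $h$. It vanishes for all $h$, with no conditions at the ends. Hence $j$ is a Jacobi field with $\nabla_tj=0$ at both ends. By (ii), $j=0$, and so $\eta=0$.
\end{proof}

\begin{remark}
The equation $\dot a+\nu a=0$ has the positive solution $\kappa^{-1/3}$, familiar from Lazutkin's coordinates \cite{L}. This is why Definition \ref{def} needs no longitudinal condition along geodesics.
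\end{remark}

To pass to Lyapunov exponents we use the criterion of Wojtkowski \cite{W1}, in the language of quadratic forms (see also \cite{M,W4}). Put $Q(J,w)=\ip Jw$ on $\R^{d-1}\times\R^{d-1}$.

\medskip
\noindent\textbf{Criterion.} \emph{Let $\mathcal A$ be a measurable symplectic cocycle over an invertible transformation preserving a finite measure, with $\log\|\mathcal A\|$ integrable. Suppose that at almost every point $\mathcal A$ does not decrease $Q$, and some iterate of the cocycle strictly increases $Q$ on all non-zero vectors. Then all Lyapunov exponents are non-zero almost everywhere.}
\medskip

We recall how it applies to billiards. Orbits which hit a corner or are tangent to a wall form a null set, and we ignore them. On a link of an orbit with velocity $v$, a variation is a pair $(J,w)\in v^\perp\times v^\perp$, with $\dot J=w$ and $\dot w=0$. At a reflection
$$J^+=UJ^-,\qquad w^+=Uw^-+\mathcal KJ^+.$$
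Here $U$ is the reflection in the tangent hyperplane, $\mathcal K$ is symmetric, $\|\mathcal K\|\leq C/s$ with $s=|\ip vN|$, and $\ip{\mathcal KJ^+}{J^+}=-2sB(\xi,\xi)$.

Thus $Q$ gains $l|w|^2$ on a link of length $l$, and it changes by $-2sB(\xi,\xi)$ at a reflection. Flat walls preserve both $Q$ and $|w|$. By \eqref{green}, a series changes $Q$ by $\Phi(\xi,\xi)$.

At a collision we use the symplectic coordinates $(J^+,w^+-\frac12\mathcal KJ^+)$. In them $Q$ is the mean of its values before and after the reflection. The invariant measure of the billiard map has density $s$, so $\log s$ is integrable, and so is the logarithm of the norm of the derivative cocycle. By Kac's formula integrability passes to the first return map to a set of collisions. The exponents are then multiplied by the mean return time. So it suffices to verify the conditions on $Q$ for the return map to any set of collisions visited by almost every orbit.

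\begin{proof}[Proof of Theorem \ref{box}]
Take $\tilde f$ in the neighborhood given by Proposition \ref{long}, and consider the return map to the top face $z=H$. If between two returns the orbit meets only flat walls, $Q$ does not decrease.

Otherwise the orbit descends to the cap, makes one series of reflections, and climbs back. Then $\ip{v_0}{e_z}<0<\ip{v_m}{e_z}$. By \eqref{theta} both numbers are at most $\theta$ in absolute value. The side walls preserve $\ip v{e_z}$, so the way down and the way up each have length at least $H/\theta$. By \eqref{green} and \eqref{focal}, the total increment of $Q$ is at least
$$\frac H\theta\big(|w_0|^2+|w_m|^2\big)+\Phi(\xi,\xi)\geq\Big(\frac H2-C\Big)\frac{W^2}\theta .$$
For $H>2C$ this is positive unless $W=0$. In that case the field vanishes by \eqref{focal}.

It remains to see that almost every orbit meets the cap. An orbit which does not is an orbit of the box $P\times(0,H)$. After unfolding, its collisions with the bottom form an orbit of the translation of a torus by $2Hv_y/|v_z|$, where $v=(v_y,v_z)$. For almost every $v$ this translation is minimal. The orbit then has to enter the open set $\{\tilde f<0\}$, a contradiction. The Criterion completes the proof.
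\end{proof}

\section{Stable hyperbolicity, Proof of Theorem \ref{stable}}

In the box a weakly focused ray is almost horizontal, so it has a very long flight in which to defocus. This feature is lost when the walls are perturbed. We therefore surround the mirror by a low dispersing fence. It intercepts the almost horizontal rays before the weak focusing has had any effect. The rays passing over it are focused strongly enough to defocus within a bounded distance. (In the plane, Bussolari and Lenci \cite{BL} also obtained hyperbolicity for a nearly flat focusing wall without waiting for every beam to defocus.)

\subsection*{The table}
Near $p=0$ write $\Sigma$ as $z=f(y)$, with $f(0)=0$ and $df(0)=0$. Fix a cap around $p$, as in Section 4. Fix $r\leq1/8$ so that the graph over $|y|\leq r$ lies in the interior of this cap. We shall choose three parameters in this order: $\sigma$ small, $H$ large, $\delta$ small. The constants $c,C$ do not depend on them.

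Put $\rho=2\sqrt d$ and consider the curved cube
$$\Pi=\Big\{x:\ |x|<\rho,\quad|x^j|<1+\frac{|x|^2}{16d}\ \text{ for }j=1,\dots,d\Big\},$$
where $x^j$ are the coordinates of $x$. It contains the open unit ball. On the sphere $|x|=\rho$ some $|x^j|$ is at least $2$, so the closure of $\Pi$ misses this sphere. Hence $\Pi$ is bounded by pieces of $2d$ spheres, which meet pairwise transversally and are dispersing for $\Pi$. The outer normal is proportional to $\pm e_j-x/(8d)$, a vector of length less than one. Therefore
\begin{equation}\label{star}
\ip xN\geq1-\frac{|x|^2}{16d}\geq\frac34\qquad\text{on }\partial\Pi .
\end{equation}

Let $\Lambda$ be the thin solid ellipsoid $|y|^2/(4\rho^2)+z^2/\sigma^2\leq1$. The fence is $\Lambda\setminus\Pi$. By Sard's theorem we can choose $\sigma$ so that $\partial\Lambda$ is transversal to the faces of $\Pi$.

Let $K$ be the closed ball of radius $r$ whose highest point is $(0,\delta)$. The body $K_0=K\cap\{z\leq f(y)\}$ is a ball with a dimple. The dimple $\Gamma=K\cap\Sigma$ is a neighborhood of $p$ in $\Sigma$. It lies in the $\varepsilon$-ball around $p$, where $\varepsilon=O(\sqrt\delta)$. We take $\delta$ so small that $\varepsilon$ is much smaller than $\sigma$. The sphere $\partial K$ meets $\Sigma$ transversally. Indeed, at a tangency the common tangent hyperplane would separate $K$ from the convex set $\{z\geq f(y)\}$, whereas their interiors intersect.

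The table is the connected component, adjacent to $\Gamma$, of
$$H\Pi\setminus\big((\Lambda\setminus\Pi)\cup K_0\big),\qquad H\geq4\rho .$$
The wall $\Gamma$ is focusing, and all the other walls are dispersing.

\subsection*{Rays leaving the mirror}
Consider a ray with direction $v$ which leaves $\Gamma$ and does not hit it at the next collision. By convexity it leaves $K$ without meeting $K_0$ and does not return to $K$. It first reaches $\partial\Pi$ at a point $\hat x=(\hat y,\hat z)$, after a distance between $1/2$ and $2\rho$. By \eqref{star}, $\ip v{N(\hat x)}\geq c$. There are two cases.

\emph{Near rays: $\hat x\in\Lambda$.} The next collision is at $\hat x$. Since $|\hat z|\leq\sigma$, we have $|\ip v{e_z}|\leq3\sigma$. At this collision
\begin{equation}\label{fence}
s\,|B(\xi,\xi)|\geq c|\xi|^2 .
\end{equation}

\emph{Far rays: $\hat x\notin\Lambda$.} The ray started in the convex set $\Lambda$ and has left it for good. So the next collision is with $\partial(H\Pi)$, after a distance at least $H/2$. Since $|\hat y|\leq\rho$, we have $|\hat z|\geq\sqrt3\,\sigma/2$, and hence $|\ip v{e_z}|\geq\sigma/(4\rho)$.

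The same alternative applies, in reversed time, to rays arriving at $\Gamma$.

\subsection*{Growth of $Q$}
Consider the return map to the set of dispersing collisions. Every orbit visits this set, because series are finite. If two dispersing collisions follow each other directly, $Q$ gains
$$s|B(\xi,\xi)|+l|w|^2+s'|B(\xi',\xi')| ,$$
which is positive for every non-zero field.

Otherwise two dispersing collisions $x_0$ and $x_{m+1}$ are separated by a series $x_1,\dots,x_m$ in $\Gamma$. Let $l_0$ and $l_m$ be the lengths of the links before and after the series. Then $Q$ gains $G+\Phi(\xi,\xi)$, where
$$G=s_0|B(\xi_0,\xi_0)|+l_0|w_0|^2+l_m|w_m|^2+s_{m+1}|B(\xi_{m+1},\xi_{m+1})| .$$
Again $G>0$ for every non-zero field. We claim that $\Phi(\xi,\xi)\geq-G/2$.

Suppose that one of the two links is near, say the incoming one. By \eqref{tiny}, $\theta\leq7\sigma$, which is less than $\theta_0$ for small $\sigma$. We have $J_-=\pi_0\xi_0+l_0w_0$, with $l_0\leq2\rho$, and both $l_0$ and $l_m$ are at least $1/2$. So \eqref{fence} gives $G\geq c(|J_-|^2+W^2)$. By \eqref{weak},
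$$\Phi(\xi,\xi)\geq-C\sigma G .$$
If the outgoing link is near, we argue in the same way with $J_+$. We fix $\sigma$ so that $7\sigma\leq\theta_0$ and $C\sigma\leq1/2$.

Suppose now that both links are far. By \eqref{tiny}, $\theta\geq c\sigma$, and therefore $m=1$ when $\varepsilon$ is small. So \eqref{focal} holds, and $|\Phi(\xi,\xi)|\leq CW^2/\sigma$ by \eqref{green}. On the other hand, $G\geq HW^2/4$. We fix $H\geq\max(4\rho,8C/\sigma)$.

The claim is proved. Thus $Q$ increases strictly at every return, and the billiard is hyperbolic by the Criterion.

\subsection*{Perturbations}
With $\sigma,H,\delta$ fixed, perturb $\Sigma$, $\partial K$, $\partial\Lambda$ and the spheres bounding $\Pi$ and $H\Pi$, independently and slightly in $C^4$. The walls remain pairwise transversal, and the dispersing ones remain dispersing. The sets $K$, $\Lambda$ and the local epigraph of $\Sigma$ remain convex. Inequality \eqref{star} and the bounds on $\hat z$ change by arbitrarily small amounts, and we used them with room to spare. So the alternative between near and far rays persists, with the same bounds on distances and on $\ip v{e_z}$, and so does \eqref{fence}. On the new mirror we still have $N=-e_z+O(\varepsilon)$, which gives \eqref{tiny}. Finally, the constants of Theorem \ref{short} are uniform in a $C^4$ neighborhood of the fixed cap. The proof of the growth of $Q$ used nothing else, so it applies to the perturbed table. Theorem \ref{stable} is proved. \qed

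\end{document}
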